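# Undecidability of Non-Abelian Brill–Noether Theory for Curves

Claude

*Autonomous unpublished manuscript*

In this paper we show that no algorithm decides which slopes and which numbers of sections per unit rank occur for semi-stable bundles, even on one fixed curve over a number field.

Weng [We] built his non-abelian zeta functions from the numbers $h^0(E)$ of semi-stable bundles. He bounded these numbers by the Clifford Lemma, worked out the Brill–Noether loci in rank two and genus two, and called for a description of all such loci. Closed formulas for the later, pure version of his zeta functions have since been found without such a description ([MR], [WZ]). The description itself has remained open. Its first question, the geography problem of [BGN], is to determine the *Brill–Noether map*
$$\mathrm{BN}(C)=\{(\mu,\lambda)\in\mathbf Q^2:\ \text{some semi-stable }E\neq0\text{ on }C\text{ has }\mu(E)=\mu,\ h^0(E)\ge\lambda\operatorname{rk}E\}.$$
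This set is known for slopes below two ([BGN], [Me]), and almost completely for hyperelliptic curves [BMNO]. Large regions of it were constructed in [T], and new points are still being found [BPN]. See [N] for the open problems. We prove that its boundary can be as complicated as any recursively enumerable set.

**Main Theorem.** *Let $\Sigma$ be a recursively enumerable set of positive integers. There are rational numbers $\mu_0<\mu_1$ and $\lambda_0<\lambda_1$, and in every sufficiently large genus a smooth projective curve $C$ defined over a number field, with the following property. For rational $x\in[0,1]$ put $(\mu_x,\lambda_x)=(1-x)(\mu_0,\lambda_0)+x(\mu_1,\lambda_1)$. Then*

*(a) every semi-stable bundle $E$ of slope $\mu_x$ on $C_{\mathbf C}$ satisfies $h^0(E)\le\lambda_x\operatorname{rk}E$;*

*(b) equality holds for some such $E$ if and only if $x=67^{-n}$ with $n\in\Sigma$. In that case it holds for a stable bundle.*

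**Corollary.** *In every sufficiently large genus there is a curve $C$ over a number field such that*

*(a) membership in $\mathrm{BN}(C)$ is undecidable;*

*(b) the least rank that realizes a point of $\mathrm{BN}(C)$ is not bounded by any computable function of the point;*

*(c) the triples $(r,d,k)$ for which some semi-stable bundle of rank $r$ and degree $d$ has $k$ independent sections are not described by any finite Boolean combination of polynomial inequalities and congruences over $\mathbf Z$.*

*The same holds for stable bundles.*

Our curves are special in moduli. We make no claim about the general curve, or about approximating $\mathrm{BN}(C)$.

The proof has three parts. In Chapter 1 we encode $\Sigma$ in the representations of a finitely presented group. In Chapter 2 we show that these representations are the equality cases of an inequality for semi-stable systems of subspaces. In Chapter 3 we turn that inequality into a Clifford inequality on a curve.

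The closest earlier result that we know is the theorem of Kühne and Yashfe [KY], that representability of matroids by subspace arrangements is undecidable. In that setting one may require maps to be invertible. Brill–Noether conditions are closed, so here invertibility has to be deduced from semi-stability. We do this by combining the Kempf–Ness theorem with Garland's method, on a complex obtained from the work of Ershov and Jaikin-Zapirain [EJ].

Throughout, $\Sigma$ is fixed, $p=67$, $\zeta=e^{2\pi i/p}$, and
$$\theta_n=\frac1p+\Big(1-\frac1p\Big)p^{-n}.$$

## Chapter 1. Groups Attached to Recursively Enumerable Sets

In this chapter we encode $\Sigma$ first in an algebra over $\mathbf F_p$, and then in the complex representations of a group. Algebras are associative and unital.

### 1.1. The Algebra

**1.1.1. An Auxiliary Algebra.** Let $A$ be the $\mathbf F_p$-algebra with generators $a,c,u,v,w,q,e$ and relations
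$$ac=ca,\quad a=uc,\quad av+cw+q=1,\quad ec=0,\quad q^2=q,\quad e^2=e.$$

**Lemma.** *(a) If $q$ kills a finite-dimensional $A\otimes\overline{\mathbf F}_p$-module, so does $e$.*

*(b) For each $x\geq1$ there is a finite $A$-module on which $q$ has rank $1$ and $e$ has rank $x$.*

*Proof.* (a) Let $N_0$ be the generalized kernel of $c$. It is a direct summand for the commuting pair $a,c$, so $N_0=aN_0+cN_0$. As $c$ is nilpotent on $N_0$, we get $N_0=aN_0$, and $a$ is injective there. But $a=uc$ kills $\ker c$. So $c$ is invertible, and $e=0$.

(b) Take $N=\mathbf F_p[a,c]/(a,c)^x$. Let $q$ and $e$ be projections with kernels $aN+cN$ and $cN$. Then $v,w$ exist, and $u$ exists because $\ker a=\ker c$. ∎

**1.1.2. Encoding of $\Sigma$.**

**Proposition.** *There is a finitely presented $\mathbf F_p$-algebra $R$ with idempotents $\epsilon_0,\epsilon_1$ such that, for finite left $R$-modules $M$,*

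*(a) $\epsilon_0M=0$ implies $\epsilon_1M=0$;*

*(b) $\{\dim\epsilon_1M:\dim\epsilon_0M=1\}=\Sigma$.*

*Proof.* By the Davis–Putnam–Robinson–Matiyasevich theorem [D], $\Sigma$ is the set of first coordinates of the positive integer solutions of a polynomial equation over $\mathbf Z$. After duplicating variables, we may replace this equation by finitely many equations
$$x_{I_1}+\dots+x_{I_s}=x_{J_1}+\dots+x_{J_t},\qquad x_I=\prod_{i\in I}x_i,\quad I\subset\{1,\dots,k\}.$$
In $A^{\otimes k}$ put $\epsilon_I=\prod_{i\in I}e_i\prod_{i\notin I}q_i$, $\epsilon_0=\epsilon_\emptyset$ and $\epsilon_1=\epsilon_{\{1\}}$. For each equation, adjoin the entries of two matrices $X,Y$ subject to
$$XY=\operatorname{diag}(\epsilon_{I_1},\dots,\epsilon_{I_s}),\qquad YX=\operatorname{diag}(\epsilon_{J_1},\dots,\epsilon_{J_t}).$$
This defines $R$. On a finite $A^{\otimes k}$-module, such $X,Y$ exist exactly when the two diagonal idempotents have the same rank. By Lemma 1.1.1(b), every solution therefore gives an $R$-module on which $\epsilon_I$ has rank $x_I$.

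Conversely, let $M$ be a finite $R$-module. The composition factors of $M\otimes\overline{\mathbf F}_p$ over $A^{\otimes k}\otimes\overline{\mathbf F}_p$ are tensor products $N_1\otimes\dots\otimes N_k$. If $\epsilon_0$ kills a factor, then $q$ kills some $N_i$, so all $\epsilon_I$ kill that factor by Lemma 1.1.1(a). Ranks of idempotents are additive, and (a) follows. If $\dim\epsilon_0M=1$, exactly one factor survives, and $q$ has rank one on each of its $N_i$. The ranks $x_i$ of $e$ on the $N_i$ then solve the equations. These ranks are a priori only non-negative, so we include from the start an equation $x_i=1+x_i'$ for each original variable $x_i$, with a new variable $x_i'\ge0$. The value $x'_i=0$ is realized by the module of Lemma 1.1.1(b) with $e$ replaced by $0$. This gives (b). ∎

### 1.2. The Group

**1.2.1. Definition.** Write $[x,y]=xyx^{-1}y^{-1}$. Let $P$ have generators $x_{ij}(r)$, for $r\in R$, $0\le i\le6$, $1\le j\le7$, $i\ne j$, and the Steinberg relations
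$$\begin{gathered}x_{ij}(r)x_{ij}(s)=x_{ij}(r+s),\qquad [x_{ij}(r),x_{jl}(s)]=x_{il}(rs)\quad(i\ne l),\\ [x_{ij}(r),x_{kl}(s)]=1\quad(j\ne k,\ i\ne l).\end{gathered}\tag{1}$$
We call $1,\dots,6$ the middle indices. With these alone we get the presentation of the Steinberg group $\mathrm{St}_6(R)$. Put
$$X_i(r)=x_{i7}(r),\qquad Z_i(r)=x_{0i}(r),\qquad z(r)=x_{07}(r).$$
The elements $z(r)$ are central.

Consider a normal subgroup of $P$ or of $\mathrm{St}_6(R)$. By the commutator relation, the set of $r$ for which it contains $x_{ij}(r)$ is the same two-sided ideal for all middle $i\ne j$. We call this ideal its *level*. The subgroup contains every $x_{kl}(r)$ with $r$ in the level.

Fix a finite generating set $S\ni1$ of $R$.

**1.2.2. Finite Presentation.**

**Lemma.** *The group $P$ is finitely presented.*

*Proof.* Krstić and McCool [KM] proved that $\mathrm{St}_n$ of a finitely generated free ring is finitely presented for $n\geq4$. Killing $x_{12}(f)$ kills all $x_{ij}(r)$ with $r$ in the ideal generated by $f$. So $\mathrm{St}_6(R)$ is finitely presented.

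All indices below are middle. Form $P'$ from $\mathrm{St}_6(R)$ by adjoining letters $X_k,Z_k$ with the relations, for $i\ne j$ and $s\in S$,
$$[x_{ij}(s),X_k]=1\ \ (k\ne j),\qquad [Z_k,x_{ij}(s)]=1\ \ (k\ne i),$$
$$[x_{ij}(1),X_j]=X_i,\quad [Z_i,x_{ij}(1)]=Z_j,\quad [X_i,X_j]=[Z_i,Z_j]=[X_i,Z_j]=1.$$
They hold in $P$ for $X_k(1),Z_k(1)$. It suffices to recover the generators and relations (1) in $P'$. The first line extends to all $s\in R$, on writing $x_{ij}(rs)=[x_{il}(r),x_{lj}(s)]$ with $l\neq k$.

For distinct $i,j,k$, conjugate $[x_{ij}(r),X_k]=1$ by $x_{jk}(1)$. We find that $x_{ij}(r)x_{ik}(-r)$ commutes with $X_jX_k$. Hence $[x_{ij}(r),X_j]=[x_{ik}(r),X_k]$. Call this element $X_i(r)$. The symmetry $x_{ij}(r)\mapsto x_{ji}(-r)$, $X_k\leftrightarrow Z_k^{-1}$, $R\mapsto R^{\rm op}$ shows that $Z_i(r)=[Z_j,x_{ji}(r)]$ is also independent of $j$.

By choosing unused auxiliary indices, we obtain all the commutation relations in (1) that do not involve $z$. Then
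$$X_i(r+s)=X_i(r)X_i(s),\qquad x_{ki}(s)X_i(r)x_{ki}(-s)=[x_{kj}(sr)x_{ij}(r),X_j]=X_k(sr)X_i(r),$$
and the relations for $Z$ follow by symmetry.

Finally put $c_i(s,r)=[Z_i(s),X_i(r)]$. Conjugating $[Z_j(-s),X_i(r)]=1$ by $x_{ji}(t)$ gives $c_j(-s,tr)\,c_i(st,r)=1$ for $i\neq j$. So $c_i(s,r)$ is independent of $i$, hence central, and it depends only on $sr$. Call it $z(sr)$. Being a central commutator, it is additive. ∎

**1.2.3. Three Subgroups.** The next lemma adapts a device of [EJ].

**Lemma.** *The group $P$ is perfect. It is generated by three finite elementary abelian $p$-subgroups, any two of which generate a nilpotent group of class at most two.*

*Proof.* Every generator is a commutator. Split the middle indices into pairs $I_a$, $a\in\mathbf Z/3$. Let $P_a$ be generated by the commuting elements
$$x_{ij}(s),\quad x_{i7}(1),\quad x_{0j}(1)\qquad(i\in I_a,\ j\in I_{a+1},\ s\in S).$$
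Iterated commutators of these give all generators of $P$. The generators of $P_a$ and $P_{a+1}$ are strictly upper triangular for the three blocks $I_a\cup\{0\}$, $I_{a+1}$, $I_{a+2}\cup\{7\}$. By (1) they generate a group of class at most two. ∎

### 1.3. Admissible Representations

**1.3.1. Definition.** For commuting operators with $X^p=Z^p=1$, put
$$\langle X,Z\rangle=\frac1p\sum_{a,b\in\mathbf F_p}\zeta^{-ab}X^aZ^b.$$
It acts by $\zeta^{uw}$ where $X=\zeta^u$ and $Z=\zeta^w$. So it is bimultiplicative on any commuting family. A finite-dimensional complex representation $\pi$ of $P$ is *admissible* if, on $\pi$,
$$z(\epsilon_0)=\zeta,\qquad x_{12}(\epsilon_0)=\langle X_1(\epsilon_0),Z_2(\epsilon_0)\rangle.\tag{2}$$
Let $U(\pi)$ be the fixed space of $x_{34}(\epsilon_1)$.

**1.3.2. Fixed Spaces.**

**Proposition.** *(a) Every admissible representation is a direct sum of representations $\pi$ with $\dim U(\pi)=\theta_n\dim\pi$ for some $n\in\Sigma$.*

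*(b) Every $n\in\Sigma$ arises in this way from an irreducible unitary admissible $\pi$.*

*Proof.* (a) An abelian group of exponent $p$ has finite image in a finite-dimensional complex representation. So we may assume that $z(r)=\zeta^{\omega(r)}$ for a linear form $\omega$. Also, the quotient $\bar R$ of $R$ by the level of $\ker\pi$ is finite.

Conjugating (2) by $x_{31}(r)$ gives $x_{32}(r\epsilon_0)=\langle X_3(r\epsilon_0),Z_2(\epsilon_0)\rangle$. Conjugating this by $x_{24}(-s)$ gives
$$x_{34}(r\epsilon_0s)=\langle X_3(r\epsilon_0),Z_4(\epsilon_0s)\rangle.\tag{3}$$
Let $r\in\epsilon_0R\epsilon_0$. The commutator of (2) with $X_2(r)$ gives $X_1(r)=X_1(\epsilon_0)^{\omega(r)}$. So $y=r-\omega(r)\epsilon_0$ satisfies $X_1(y)=1$. Then $X_3(y)=1$, and $x_{34}(y)=1$ by (3). Since $z(\epsilon_0)\neq1$, we conclude that $\epsilon_0\bar R\epsilon_0=\mathbf F_p\epsilon_0\ne0$.

Thus $\bar R\epsilon_0$ is the projective cover of a simple module $M$ with $\dim\epsilon_0M=1$, and $\epsilon_0$ kills every other simple $\bar R$-module. By Proposition 1.1.2, $\epsilon_1$ also kills the others, and $n=\dim\epsilon_1M$ lies in $\Sigma$. Hence $\bar R\epsilon_1\simeq(\bar R\epsilon_0)^n$. In other words, there are $r_l\in\bar R\epsilon_0$ and $s_l\in\epsilon_0\bar R$ with
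$$\epsilon_1=\sum_{l=1}^nr_ls_l,\qquad s_kr_l=\delta_{kl}\epsilon_0.$$

By (3), $x_{34}(\epsilon_1)=\prod_l\langle X_3(r_l),Z_4(s_l)\rangle$. The operators $Z_3(s_k)$ and $X_4(r_k)$ permute the $p^{2n}$ joint eigenspaces of the $X_3(r_l),Z_4(s_l)$ transitively. So these eigenspaces have equal dimension. On the one labelled $(u,w)\in\mathbf F_p^n\times\mathbf F_p^n$, the operator $x_{34}(\epsilon_1)$ acts by $\zeta^{u\cdot w}$. The proportion of labels with $u\cdot w=0$ is $\theta_n$.

(b) Take $M$ with $\dim\epsilon_0M=1$ and $\dim\epsilon_1M=n$. By Proposition 1.1.2(a), we may pass to a composition factor and assume $M$ simple. Write $\epsilon_0m=\xi(m)v$, with $\xi(v)=1$. Let $P$ act on the space with orthonormal basis $M^6$ as follows:

- $x_{ij}(r)$ adds $rm_j$ to $m_i$, for middle $i,j$;
- $X_i(r)$ adds $rv$ to $m_i$;
- $Z_j(r)$ multiplies by $\zeta^{\xi(rm_j)}$, and $z(r)$ by $\zeta^{\xi(rv)}$.

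Relations (1) and (2) are immediate. Since $M$ is simple, the image contains all translations and all characters of $M^6$, so the representation is irreducible. The permutation $x_{34}(\epsilon_1)$ has order $p$ and fixes a proportion $p^{-n}$ of the basis. So it has $\theta_n|M|^6$ orbits. ∎

## Chapter 2. Semi-Stable Systems of Subspaces

A local system can be recorded by the graphs of its transport maps. In this chapter we allow arbitrary subspaces in place of graphs. We show that, on a complex with expanding links, semi-stability excludes the degenerate ones.

### 2.1. The Complex

**2.1.1. Construction.** Complexes of the following kind appear in [KO]. The eigenvalue estimate is that of [EJ].

**Proposition.** *There are a finite connected two-dimensional simplicial complex $\mathcal Y$, a surjection $\pi_1(\mathcal Y,v_0)\to P$, and integers $\kappa,h\ge p$ with the following properties. Every vertex lies on $2\kappa$ edges, and every edge on $h$ triangles. For every function $f$ from the vertices of a link to a Hilbert space,*
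$$\operatorname*{mean}_{x\sim y}\langle f(x),f(y)\rangle\le\tfrac18\operatorname{mean}\|f\|^2+\tfrac78\|\operatorname{mean}f\|^2,\tag{4}$$
*where the left side is averaged over the oriented edges of the link.*

*Proof.* Take three copies $H_1,H_2,H_3$ of a non-trivial elementary abelian $p$-group, surjecting onto the subgroups of Lemma 1.2.3. Let $Q$ be the largest class-two quotient of $H_1*H_2*H_3$. It is finite. For $\{a,b,c\}=\{1,2,3\}$ put $Q_a=\langle H_b,H_c\rangle$. The retractions killing one factor show that $Q_a$ is the largest class-two quotient of $H_b*H_c$, that $Q_a\cap Q_b=H_c$, and that $Q_a\cap H_a=1$.

Let $\mathcal Y$ have vertices $\coprod Q/Q_a$, edges $\coprod Q/H_a$ and triangles $Q$, with incidence given by inclusion. Then $h=|H_1|$ and $\kappa=|Q_1|/h$.

The map $H_1*H_2*H_3\to Q\times P$ is onto, because $Q$ is nilpotent and $P$ is perfect. By Lemma 1.2.3, the image of $H_b*H_c$ projects isomorphically onto $Q_a$. So the same construction for $Q\times P$ gives a connected Galois covering of $\mathcal Y$ with group $P$.

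A link is the bipartite graph with vertices $Q_a/H_b\sqcup Q_a/H_c$ and edges $Q_a$. Let $\Pi_b,\Pi_c$ be the averages over $H_b,H_c$. Its second normalized eigenvalue is at most the largest norm of $\Pi_b\Pi_c$ in a non-trivial irreducible representation of $Q_a$. In dimension one this norm is zero. Otherwise there are $x\in H_b$ and $y\in H_c$ whose commutator acts as a scalar different from $1$. The averages over $\langle x\rangle$ and $\langle y\rangle$ then satisfy $\Pi_x\Pi_y\Pi_x=\Pi_x/p$. So the norm is at most $p^{-1/2}<1/8$, which gives (4). ∎

**2.1.2. Spectral Gap.** We recall a standard consequence of Garland's method ([G], [O]).

**Lemma.** *For a unitary local system on $\mathcal Y$, let $\mathsf A$ be the operator on $0$-cochains that averages the transported values at neighbouring vertices. Every eigenvalue of $\mathsf A$ other than $1$ is at most $1/7$.*

*Proof.* Let $\mathsf Af=\alpha f$. Transport to a vertex $v$ the values of $f$ on its link. Their mean is $\alpha f(v)$. By flatness, inner products across edges of the link are unchanged. Averaging (4) over $v$ gives $\alpha\le\frac18+\frac78\alpha^2$, that is, $(7\alpha-1)(\alpha-1)\ge0$. ∎

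### 2.2. An Inequality for Stable Systems

**2.2.1. Definition.** A *system* $\mathbf S$ consists of finite-dimensional complex vector spaces $V_v$ at the vertices, subspaces $W_e\subset V_u\oplus V_v$ at the edges $e=\{u,v\}$, and a subspace $U\subset V_{v_0}$. Subspaces $V_v'\subset V_v$ define a subsystem by intersection, and a quotient system by taking images. Put
$$\operatorname{rk}\mathbf S=\sum_v\dim V_v,\qquad d_0(\mathbf S)=\sum_e\dim W_e.$$
Let $\delta(\mathbf S)$ be the sum of the dimensions of the kernels and cokernels of all projections $W_e\to V_v$, $v\in e$. For a triangle $\sigma$ put
$$T_\sigma=\Big\{(y_v)\in\bigoplus_{v\in\sigma}V_v:\ y_u+y_v\in W_{\{u,v\}}\text{ for all }u\ne v\Big\},$$
$$\eta_\sigma=3\sum_{e\subset\sigma}\dim W_e-\sum_{v\in\sigma}\dim V_v-6\dim T_\sigma,\qquad \eta_0=\sum_\sigma\eta_\sigma.$$
In short exact sequences, $\delta$ and $\dim T_\sigma$ are subadditive. So $\eta_0-\delta$ is superadditive.

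If $\delta=0$, each $W_e$ is the graph of an isomorphism. Then $\eta_0\ge0$, with equality exactly when these isomorphisms form a local system. An admissible representation $\pi$ gives such a system $\mathbf S(\pi)$, with $U=U(\pi)$.

**2.2.2. One Triangle.** Choose Hermitian metrics on the $V_v$. For $e=\{u,v\}$, let $\mathsf X_{ev}\in\operatorname{End}V_v$ be the diagonal block of the orthogonal reflection of $V_u\oplus V_v$ with fixed space $W_e$. Below, $\|\cdot\|$ is the Hilbert–Schmidt norm.

**Lemma.** *Writing $e,e'$ for the two edges of $\sigma$ at $v$,*
$$6\eta_\sigma\ \ge\ \sum_{v\in\sigma}\Big(\|\mathsf X_{ev}\|^2+\|\mathsf X_{e'v}\|^2-8\operatorname{tr}(\mathsf X_{ev}\mathsf X_{e'v})\Big).$$

*Proof.* Put $a=\sum_{v\in\sigma}\dim V_v$ and $b=\sum_{e\subset\sigma}\dim W_e$. Consider the space $\bigoplus_{e\subset\sigma}\bigoplus_{v\in e}V_v$, of dimension $2a$. Let $\mathsf R$ be its reflection with fixed space $\bigoplus W_e$, and let $\mathsf J$ swap the two copies of each $V_v$.

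The fixed spaces of $\mathsf R$ and $\mathsf J$ meet in $T_\sigma$. So their orthogonal complements meet in dimension $\dim T_\sigma+a-b$. The unitary operator $\mathsf U=\mathsf{RJ}$ fixes both intersections. Therefore
$$36(2\dim T_\sigma+a-b)\le\|1+2\mathsf U+2\mathsf U^2+\mathsf U^3\|^2=20a+\operatorname{Re}\operatorname{tr}(16\mathsf U+8\mathsf U^2+2\mathsf U^3).\tag{5}$$

Write $\mathsf R=\mathsf X+\mathsf Y$, where $\mathsf X$ is the block diagonal part. The operators $\mathsf J$ and $\mathsf Y$ permute the six summands as two transpositions in the regular action of the symmetric group $S_3$. Only words giving the identity permutation contribute to a trace. Thus
$$\operatorname{tr}\mathsf U=0,\qquad\operatorname{tr}\mathsf U^2=2\sum_{v\in\sigma}\operatorname{tr}(\mathsf X_{ev}\mathsf X_{e'v}),\qquad\operatorname{tr}\mathsf U^3=\operatorname{tr}(\mathsf{YJ})^3.$$
Since $\mathsf Y$ has operator norm at most one, $|\operatorname{tr}\mathsf U^3|\le\|\mathsf Y\|^2=2a-\|\mathsf X\|^2$. Substitution in (5) gives the lemma. ∎

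**2.2.3. All Triangles.** Call $\mathbf S$ *$d_0$-stable* if all its proper non-zero subsystems have smaller ratio $d_0/\operatorname{rk}$.

**Proposition.** *If $\mathbf S$ is $d_0$-stable and $|d_0(\mathbf S)/\operatorname{rk}\mathbf S-\kappa|\le2$, then $\eta_0(\mathbf S)\ge\delta(\mathbf S)$.*

*Proof.* Put $t=d_0/\operatorname{rk}$. By the Hilbert–Mumford criterion, $(W_e)$ is a stable point of the product of Grassmannians, for the Plücker polarization and the group $\{(g_v)\in\prod\mathrm{GL}(V_v):\prod\det g_v=1\}$. By the Kempf–Ness theorem [KN], its moment map vanishes for suitable metrics. This means that
$$\sum_{e\ni v}\tfrac12(1+\mathsf X_{ev})=t\cdot 1\qquad\text{for every }v.$$
So the mean of the $\mathsf X_{ev}$ at $v$ is the scalar $s=(t-\kappa)/\kappa$, and $|s|<1/16$.

Put $\mathcal X=\sum_{v\in e}\|\mathsf X_{ev}\|^2$. Sum Lemma 2.2.2 over all triangles, and apply (4) to $e\mapsto\mathsf X_{ev}$ on each link. A link has $2\kappa$ vertices and $\kappa h$ edges, so
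$$6\eta_0\ge h\mathcal X-\tfrac h2\mathcal X-8\kappa hs^2\operatorname{rk}\mathbf S.$$
The block $\mathsf X_{ev}$ equals $1$ on $W_e\cap V_v$ and $-1$ on $W_e^\perp\cap V_v$. Hence $\mathcal X\ge\delta$. Moreover,
$$2\kappa|s|\operatorname{rk}\mathbf S=\Big|\sum_{v\in e}(\dim W_e-\dim V_v)\Big|\le\delta.$$
Thus $6\eta_0\ge h(\frac12-4|s|)\delta\ge h\delta/4\ge6\delta$. ∎

### 2.3. Extremal Systems

**2.3.1. Counting Functions.** Let $j$ run over the vertices, the edges and one more symbol $*$. Put $W_v=V_v$ and $W_*=U$, so that all $W_j$ lie in $\bigoplus V_v$.

A *counting function* is the dimension of the solution space of a fixed finite set of homogeneous linear equations over $\overline{\mathbf Q}$, in which each unknown is a vector in a specified $W_j$. Examples are $\dim W_j$ and $\dim T_\sigma$. A sum of counting functions is a counting function. Shrinking the $W_j$ by total codimension $c$ lowers a counting function by $O(c)$.

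A *test* is an integer linear combination of the $\dim W_j$, minus a counting function. For example, $\eta_0$ is a test.

**Lemma.** *There are a test $\eta_1$ and a positive integer $C_1$ such that $\eta_1\ge-C_1\delta$ on all systems, and such that $\delta=\eta_0=\eta_1=0$ holds exactly for the systems $\mathbf S(\pi)$ with $\pi$ admissible.*

*Proof.* By Lemma 1.2.2 and (2), a local system comes from an admissible representation of $P$ exactly when finitely many operators $\alpha_i$ vanish on $V_{v_0}$. Here each $\alpha_i$ is a $\overline{\mathbf Q}$-linear combination of edge loops. Let $\mathbf e$ be such a combination lifting $\frac1p\sum_{a\in\mathbf F_p}x_{34}(a\epsilon_1)$.

For any such combination $\alpha$, there is a counting function $k_\alpha$ that equals $\dim\ker\alpha$ whenever $\delta=0$. Its unknowns are a vector $y\in V_{v_0}$ and, for each loop, a vector at each successive vertex, starting from $y$. The sums of consecutive vectors must lie in the corresponding $W_e$, and the given combination of the final vectors must vanish. Define $k'$ in the same way from $\mathbf e-1$, with $y\in U$. Put
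$$\eta_1=\sum_i(\dim V_{v_0}-k_{\alpha_i})+(\dim U-k')+(\dim V_{v_0}-k'-k_{\mathbf e}).$$
If $\delta=0$, every bracket is non-negative. For a local system, they all vanish exactly when it is admissible and $U=\ker(\mathbf e-1)=U(\pi)$.

In a general system, the dimensions of all $V_v$ and $W_e$ agree up to $O(\delta)$. Shrink each $W_e$ to a complement of $(W_e\cap V_u)\oplus(W_e\cap V_v)$. Enlarge all $V_v$ to their maximal dimension, and then enlarge each $W_e$ to the graph of an isomorphism. The new system has $\delta=0$, and $\eta_1$ has changed by $O(\delta)$. ∎

**2.3.2. Equality Cases.** Let $m\geq3$ be the number of vertices, so that there are $m\kappa$ edges. Put
$$w=m(\kappa+1),\qquad\deg\mathbf S=w\operatorname{rk}\mathbf S+d_0(\mathbf S)+\dim U,\qquad\nu_n=w+\kappa+\frac{\theta_n}m.$$
Call $\mathbf S$ *$\nu$-bounded* if every subsystem, including $\mathbf S$, satisfies $\deg\le\nu\operatorname{rk}$.

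**Theorem.** *There are a non-zero counting function $\psi$ and an integer $K>0$ such that, for $\nu\in[w+\kappa,w+\kappa+1]$, every $\nu$-bounded system satisfies*
$$\psi(\mathbf S)\le K(\deg\mathbf S+\nu\operatorname{rk}\mathbf S).$$
*Equality forces $\deg\mathbf S=\nu\operatorname{rk}\mathbf S$. It occurs for a non-zero $\nu$-bounded system if and only if $\nu=\nu_n$ with $n\in\Sigma$.*

*Proof.* Put $\Delta=\nu\operatorname{rk}\mathbf S-\deg\mathbf S\ge0$. Filter $\mathbf S$ with $d_0$-stable factors whose ratios $d_0/\operatorname{rk}$ are non-increasing. These ratios are at most $\kappa+1$. Let $\rho$ be the total rank of the factors with ratio below $\kappa-2$. They form a quotient of degree at most $(w+\kappa-1)\rho\le(\nu-1)\rho$. Boundedness of the corresponding subsystem gives $\rho\le\Delta$.

On these low factors, $\eta_0-\delta$ is bounded by a constant times the rank. On the other factors it is non-negative by Proposition 2.2.3. So $\eta_0\ge\delta-O(\Delta)$. For all large $K$, the test $\eta=(C_1+1)\eta_0+\eta_1$ therefore satisfies
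$$\eta+K\Delta\ge\delta+\Delta.$$
Put $\psi=2K\deg-\eta$. For large $K$ this is a non-zero counting function, and the inequality follows.

Equality holds exactly when $\Delta=\delta=\eta_0=\eta_1=0$. By Lemma 2.3.1 and Proposition 1.3.2(a), $\mathbf S$ is then a direct sum of systems with $\deg/\operatorname{rk}=\nu_n$ for various $n\in\Sigma$. These ratios are at most $\nu$ and have weighted mean $\nu$. So they all equal $\nu$.

Conversely, take $\pi$ as in Proposition 1.3.2(b). We must show that $\mathbf S(\pi)$ is $\nu_n$-bounded. We use the passage from a spectral gap to dimension expansion, as in [LZ]. Let $r=\operatorname{rk}\mathbf S(\pi)$, and let $\mathbf S'$ be a subsystem of rank $sr$. The orthogonal projections onto the $V'_v$ form a $0$-cochain $\Pi$ of $\operatorname{End}\pi$. The flat sections of $\operatorname{End}\pi$ are scalars, and $\|\Pi-s\|^2=s(1-s)r$. The dimension of the intersection of two subspaces is at most the trace of the product of their projections. So Lemma 2.1.2 gives
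$$d_0(\mathbf S')\le\kappa\langle\mathsf A\Pi,\Pi\rangle\le\kappa sr-\tfrac67\kappa s(1-s)r.$$
Also,
$$\dim(U\cap V_{v_0}')\le\min(\dim U,sr)\le s\dim U+s(1-s)r.$$
Adding these, we get $\deg\mathbf S'\le s\deg\mathbf S(\pi)=\nu_n\operatorname{rk}\mathbf S'$. ∎

## Chapter 3. Brill–Noether Loci

In this chapter we first realize $\psi$ as $h^0(F\otimes\mathcal W)$ for a fixed bundle $\mathcal W$. We then remove $\mathcal W$ by passing to a cover.

Curves are smooth, projective and connected. All curves, covers and auxiliary bundles that we choose are defined over $\overline{\mathbf Q}$. The bundles whose sections we count are arbitrary complex ones. In characteristic zero, tensor products and finite pull-backs preserve semi-stability.

### 3.1. Preparations

**3.1.1. Slopes.** Let $t_1\ge\dots\ge t_r$ be the Harder–Narasimhan slopes of a bundle $G$, each repeated according to its rank. Put $\operatorname{Tr}\phi(G)=\sum\phi(t_i)$, and write $t_+=\max(t,0)$. For convex $\phi$, the function $\operatorname{Tr}\phi$ is subadditive in exact sequences of bundles, because the polygon of an extension lies below that of the direct sum.

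The Clifford Lemma [BGN, Theorem 2.1] says that $h^0\le\operatorname{rk}+\deg/2$ for semi-stable bundles of slope in $[0,2g-2]$. Together with Riemann–Roch, it gives for every bundle in genus $g$
$$h^0(G)\le\operatorname{Tr}\chi(G),\qquad\chi(t)=\max(0,\ 1+t/2,\ 1+t-g).\tag{6}$$

When we compare a curve with a cover of it, we divide degrees on the cover by the degree of the cover. Pull-back then preserves slopes, and we often omit it from the notation. By adjunction and duality, for a finite cover $\pi$ and a semi-stable $E$ of slope $t$,
$$\text{all slopes of }\pi_*E\text{ lie in }[t-\deg\omega_\pi,\ t].\tag{7}$$
Moreover $\mu(\pi_*E)=\mu(E)+\mu(\pi_*\mathcal O)$ for every bundle $E$.

**3.1.2. Towers.** Let $M$ be a line bundle of degree $b>g(Y)$ on a curve $Y$. A *tower of step $b$ and height $N$* is the fibre product $f:Y'\to Y$ of $N$ double covers defined by sections of $M^2$ with reduced, pairwise disjoint zero divisors. Then $f_*\mathcal O=(\mathcal O\oplus M^{-1})^{\otimes N}$, and $Y'$ is smooth and connected.

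**Lemma 1.** *For convex $\phi$ and a bundle $G$ on $Y'$ with slopes $t_i$,*
$$\operatorname{Tr}\phi(f_*G)\le\sum_i\sum_{j=0}^N\binom Nj\phi(t_i-jb).$$

*Proof.* By induction and subadditivity, assume that $N=1$ and that $G$ is semi-stable of rank $r$ and slope $t$. By (7), the $2r$ slopes of $f_*G$ lie in $[t-b,t]$. Their mean is $t-b/2$. Now use convexity. ∎

**Lemma 2.** *Let $\mathcal W$ be a bundle on $Y$, let $\lambda>0$, and put $\ell(t)=\lambda(t-\nu+b)_+/b$. Suppose that $h^0(F\otimes\mathcal W)\le\ell(t)\operatorname{rk}F$ for every semi-stable $F$ on $Y$ of slope $t\le\nu$, with strict inequality when $\nu-b<t<\nu$.*

*Then $h^0(G\otimes\mathcal W)\le\lambda\operatorname{rk}G$ for every semi-stable $G$ of slope $\nu$ on $Y'$. Equality is attained at slope $\nu$ on $Y'$ if and only if it is attained at slope $\nu$ on $Y$.*

*Proof.* By (7) and Lemma 1, $h^0(G\otimes\mathcal W)\le\operatorname{Tr}\ell(f_*G)\le\lambda\operatorname{rk}G$. If equality holds, it holds for each Harder–Narasimhan factor of $f_*G$. Some factor has slope greater than $\nu-b$, and so it has slope $\nu$. For the converse, pull back. ∎

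### 3.2. A Twisted Clifford Inequality

**3.2.1. The Curve $B$.** Put $L_0=mw+m\kappa+1$. Let $B\to\mathbf P^1$ be a tower of step $3$ and degree $L\ge L_0+w+\kappa+1$. From now on, degrees on $B$ are the ordinary ones. By (6) on $\mathbf P^1$ and Lemma 1 of 3.1.2, every bundle $G$ on $B$ with all slopes in $[0,L]$ satisfies
$$\deg G\ge L\,(h^0(G)-\operatorname{rk}G).\tag{8}$$

Choose disjoint reduced divisors $D_j$ on $B$, of degree $w$ when $j$ is a vertex and of degree $1$ otherwise. Their sum $D$ has degree $L_0$. If $V$ is a vector space with subspaces $W_j$, and $V'\subset V$, put
$$\deg V'=\sum_j\deg D_j\cdot\dim(W_j\cap V').$$
If the sum of the vertex spaces $W_v$ is direct, the *associated system* consists of the $W_v$, the $W_e\cap(W_u+W_v)$, and $W_*\cap W_{v_0}$.

Take the equations defining $\psi$. Add unknowns and equations expressing that each unknown in $W_e$ lies in $W_u+W_v$, and that each unknown in $W_*$ lies in $W_{v_0}$. The resulting matrix defines a map
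$$\bigoplus_i\mathcal O(-D_{j_i})\longrightarrow\mathcal O^{\oplus l},$$
with one summand on the left for each unknown. Let $\mathcal W$ be its kernel.

For a bundle $F$ put $V=H^0(F)$ and $W_j=H^0(F(-D_j))$. If the sum of the $W_v$ is direct, with associated system $\mathbf S$, then
$$h^0(F\otimes\mathcal W)=\psi(\mathbf S).\tag{9}$$

**3.2.2. Extremal Bundles.**

**Theorem.** *Let $\nu\in[w+\kappa,w+\kappa+1]$. Every semi-stable $F$ on $B$ of slope $t\le\nu$ satisfies*
$$h^0(F\otimes\mathcal W)\le K(t+\nu)_+\operatorname{rk}F.$$
*Equality occurs with $t=\nu$ if and only if $\nu=\nu_n$ with $n\in\Sigma$.*

*Proof.* We may assume $t\ge0$. Let $V'\subset H^0(F)$ generate the subsheaf $G$, with saturation $\tilde G$. Put $\rho=\dim V'-\operatorname{rk}G$. By (8), $\deg G\ge L\rho$. At a point $x\in D_j$, the space $W_j\cap V'$ maps to $\ker(G_x\to\tilde G_x)$, and the kernel of this map has dimension at most $\rho$. So $\tilde G/G$ has length at least $\deg V'-L_0\rho$. Therefore
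$$\deg V'+\nu\rho\le\deg\tilde G\le t\operatorname{rk}G.$$
In particular,
$$\deg V'\le\nu\dim V',\qquad\deg V'+\nu\dim V'\le(t+\nu)\operatorname{rk}F.\tag{10}$$

The sum of the $W_v$ is direct. Otherwise a minimal dependent family of $k\le m$ vectors from different $W_v$ would span a space of dimension $k-1$ and degree at least $kw>\nu(k-1)$, contrary to (10). By (10), the associated system is $\nu$-bounded. The inequality and the necessity of the condition on $\nu$ now follow from (9), (10) and Theorem 2.3.2.

Conversely, let $\nu=\nu_n$ with $n\in\Sigma$. Let $\mathbf S$ be an equality case of Theorem 2.3.2, and put $V=\bigoplus V_v$. Then every subspace $V'\subset V$ satisfies $\deg V'\le\nu\dim V'$. Indeed, this holds for $\bigoplus(V'\cap V_v)$, and each further dimension of $V'$ adds at most $m\kappa+1\le\nu$ to the degree.

Let $F\subset V\otimes\mathcal O(D)$ consist of the sections whose polar parts along $D_j$ lie in $W_j$. Then $\mu(F)=\nu$ and $W_j\subset H^0(F(-D_j))$. So $h^0(F\otimes\mathcal W)\ge\psi(\mathbf S)=2K\nu\operatorname{rk}F$.

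It remains to show that $F$ is semi-stable. Let $\tilde G$ be the first step of its Harder–Narasimhan filtration, and put $G=\tilde G\cap(V\otimes\mathcal O)$. Since $\tilde G(-D)\subset G\subset V\otimes\mathcal O$, the slopes of $G^\vee$ lie in $[0,L_0]$. Let $V'$ be minimal with $G\subset V'\otimes\mathcal O$, and put $\rho=\dim V'-\operatorname{rk}G$. Then $h^0(G^\vee)\ge\dim V'$, so $\deg G\le-L\rho$ by (8). Hence
$$\deg\tilde G\le\deg G+\deg V'\le-L\rho+\nu(\operatorname{rk}G+\rho)\le\nu\operatorname{rk}\tilde G.\qquad∎$$

Put $J=[w+\kappa,w+\kappa+\frac12]$. The theorem covers all slopes $t\le w+\kappa+1$. For larger $t$ we have $h^0(F\otimes\mathcal W)=O(t\operatorname{rk}F)$ by (6), since $\mathcal W$ is a subsheaf of a trivial bundle. So there is $\Lambda>0$ such that, for all $\nu\in J$ and all semi-stable $F$ of any slope $t$,
$$h^0(F\otimes\mathcal W)\le\phi_\nu(t)\operatorname{rk}F,\qquad\phi_\nu(t)=K(t+\nu)_++\Lambda(t-\nu)_+.\tag{11}$$

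### 3.3. Removal of the Twist

**3.3.1. Statement.**

**Theorem.** *Let $B$ be any curve, $\mathcal W\neq0$ a bundle on it, and $J\subset(0,\infty)$ a compact interval. Suppose that (11) holds for some integer $K>0$ and some $\Lambda>0$. Then there are a cover $C\to B$, a line bundle $A$ on $B$, and a strictly increasing affine function $\lambda$ with integer coefficients, such that every semi-stable $E$ on $C$ of normalized slope $\nu\in J$ satisfies*
$$h^0(E\otimes A)\le\lambda(\nu)\operatorname{rk}E.$$
*Equality is attained at $\nu$ if and only if some semi-stable $F$ of slope $\nu$ on $B$ has $h^0(F\otimes\mathcal W)=2K\nu\operatorname{rk}F$.*

The curve $C$ will be a fibre product of two covers. The first contains $\mathcal W$ in its structure sheaf. The second is a tall tower, which makes a bundle lose sections unless it is pulled back from that tower.

**3.3.2. Construction.** Let $g=g(B)$ and $k=\operatorname{rk}\mathcal W+1$. By a theorem of Deopurkar and Patel [DP, Theorem 1.1], for every line bundle $A$ of sufficiently large degree $a$ there is a smooth cover $B_1\to B$ of degree $k$ whose structure sheaf has direct image $\mathcal O\oplus(\mathcal W\otimes A^{-1})$. Put
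$$b=a-2g,\qquad t_0=-2g-2,\qquad\gamma=\frac ak+\frac{k-1}k\mu(\mathcal W)-\mu_{\max}(\mathcal W).$$
Fix $a$ so large that, for all $\nu\in J$,
$$a>\mu_{\max}(\mathcal W),\qquad b>\max(g,2\nu+1),\qquad\nu+a-2b\le-2,\qquad\gamma\ge2(\nu-t_0).$$

Let $B'\to B$ be a tower of step $b$ and height $N$, branched away from the branch locus of $B_1$. Put $C=B_1\times_BB'$, with projection $\pi:C\to B'$. This curve is smooth, and it is connected because $h^0(\mathcal O_C)=1$. All degrees are normalized with respect to $B$. Define
$$\beta(t)=\chi(t+2g),\qquad\lambda(\nu)=(\nu+a+1-g)+N(\nu+g+1)+2K\nu.$$
The function $\beta$ is convex and vanishes for $t\le t_0$, and $\beta(\nu)=\nu+g+1$.

By Lemma 1 of 3.1.2, together with (6) and (11), bundles $G$ on $B'$ satisfy
$$h^0(G\otimes A)\le(\nu+a+1-g)\operatorname{rk}G+N\operatorname{Tr}\beta(G)\qquad\text{if }\mu_{\max}(G)\le\nu,\tag{12}$$
$$h^0(G\otimes\mathcal W)\le\operatorname{Tr}\phi_\nu(G)\qquad\text{if }\mu_{\max}(G)\le\nu+1.\tag{13}$$
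We choose $N$ at the end. **All implied constants below are independent of $N$, $E$ and $\nu$.**

**3.3.3. Proof of the Theorem.** Let $E$ be semi-stable of rank $r$ and slope $\nu$. Let $\mathcal U\subset\pi_*E$ be the Harder–Narasimhan piece with slopes at least $t_0$, and put $\mathcal Q=(\pi_*E/\mathcal U)\otimes A$. Then
$$h^0(E\otimes A)\le h^0(\mathcal U\otimes A)+h^0(\mathcal Q).\tag{14}$$
Let $\mathcal N$ and $E'$ be the kernel and image of $\pi^*\mathcal U\to E$. Put
$$\varepsilon_1=\nu\operatorname{rk}\mathcal U-\deg\mathcal U,\qquad\varepsilon_2=r-\operatorname{rk}E',\qquad\varepsilon=\varepsilon_1+\varepsilon_2.$$
These numbers are non-negative by (7).

*Step 1: the first term of (14).* The subsheaf $\pi_*\mathcal N$ of $\mathcal U\oplus(\mathcal U\otimes\mathcal W\otimes A^{-1})$ meets the first summand trivially. So it embeds in the second. If $\mathcal N\ne0$, this gives
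$$\mu(\mathcal N)+\tfrac{k-1}k(\mu(\mathcal W)-a)\le\nu+\mu_{\max}(\mathcal W)-a,$$
that is, $\mu(\mathcal N)\le\nu-\gamma$. Since $\deg E'\le\nu\operatorname{rk}E'$, we obtain $\gamma\operatorname{rk}\mathcal N\le\varepsilon_1$. In particular $\operatorname{rk}\mathcal U=r+O(\varepsilon)$.

On $[t_0,\nu]$, convexity gives $\beta(t)\le\beta(\nu)(1-2(\nu-t)/\gamma)$. Hence
$$\operatorname{Tr}\beta(\mathcal U)\le\beta(\nu)\Big(\operatorname{rk}\mathcal U-\frac{2\varepsilon_1}\gamma\Big)\le\beta(\nu)\Big(r-\varepsilon_2-\frac{\varepsilon_1}\gamma\Big)\le r\beta(\nu)-\frac\varepsilon\gamma.$$
By (12),
$$h^0(\mathcal U\otimes A)\le(\lambda(\nu)-2K\nu)\,r-N\varepsilon/\gamma+O(\varepsilon).\tag{15}$$

*Step 2: comparison of $\mathcal Q$ with $\mathcal U\otimes\mathcal W$.* Call a coherent sheaf on $B'$ *small* if its rank and the absolute value of its degree are $O(\varepsilon)$, and all its subsheaves have degree at most $O(\varepsilon)$. Given the first two conditions, the last is equivalent to all quotients having degree at least $-O(\varepsilon)$. Smallness is preserved by extensions and by tensoring with a fixed line bundle from $B$. It is therefore preserved by tensoring with $\mathcal W^\vee$.

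Pushing forward $\pi^*\mathcal U\to E$ and dividing by $\mathcal U$ gives a map
$$u:\mathcal U\otimes\mathcal W\to\mathcal Q,\qquad\ker u=\pi_*\mathcal N\otimes A,\qquad\operatorname{coker}u=\pi_*(E/E')\otimes A.$$
We have $\nu\operatorname{rk}\mathcal N-\varepsilon_1\le\deg\mathcal N\le\nu\operatorname{rk}\mathcal N$. So $\mathcal N$ and $E/E'$ have rank and degree $O(\varepsilon)$, and the same holds for $\ker u$ and $\operatorname{coker}u$. By (7), the slopes of $\mathcal U\otimes\mathcal W$ are bounded above and those of $\mathcal Q$ are bounded below. Thus $\ker u$ and $\operatorname{coker}u$ are small.

*Step 3: the second term of (14).* Form the push-out
$$\begin{matrix}\mathcal U\otimes\mathcal W\otimes\mathcal W^\vee&\xrightarrow{\ u\otimes1\ }&\mathcal Q\otimes\mathcal W^\vee\\ \downarrow&&\downarrow\\ \mathcal U&\xrightarrow{\quad j\quad}&G\end{matrix}$$
in which the left arrow is the contraction. Then $\ker j$ is a quotient of $\ker u\otimes\mathcal W^\vee$, and $\operatorname{coker}j=\operatorname{coker}u\otimes\mathcal W^\vee$. So $\operatorname{rk}G=r+O(\varepsilon)$, and every subsheaf $G'\subset G$ satisfies
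$$\deg G'\le\deg j^{-1}(G')+O(\varepsilon)\le\nu\operatorname{rk}G'+O(\varepsilon).$$
It follows that the slopes $t_i$ of $G$ modulo torsion satisfy $\sum(t_i-\nu)_+=O(\varepsilon)$.

Divide $G$ by its torsion, and then by its Harder–Narasimhan piece with slopes greater than $\nu+1$. This piece has rank $O(\varepsilon)$. Call the quotient $\bar G$. By (13),
$$h^0(\bar G\otimes\mathcal W)\le2K\nu r+O(\varepsilon).$$

The right arrow of the square induces a map $\mathcal Q\to\bar G\otimes\mathcal W$. Its composite with $u$ is $(\mathcal U\to\bar G)\otimes1$. So its kernel $\mathcal K$ has rank $O(\varepsilon)$. Now $\mathcal K\otimes A^{-1}\subset\pi_*E/\mathcal U$ has all slopes below $t_0$, where $\beta$ vanishes. By (12), $h^0(\mathcal K)=O(\varepsilon)$. Therefore
$$h^0(\mathcal Q)\le2K\nu r+O(\varepsilon).\tag{16}$$

*Step 4: conclusion.* By (14), (15) and (16), we can fix $N$ so large that
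$$h^0(E\otimes A)\le\lambda(\nu)r-\varepsilon$$
for all $E$ and all $\nu\in J$. This proves the inequality.

If equality holds in the theorem, then $\varepsilon=0$. So $\mathcal U$ is semi-stable of rank $r$ and slope $\nu$, and $u$ is an isomorphism. By (14), (15) and (16), $h^0(\mathcal U\otimes\mathcal W)=2K\nu r$. Lemma 2 of 3.1.2 applies because $b>2\nu$, and it gives the required $F$ on $B$.

Conversely, given $F$, let $E$ be its pull-back to $C$. The direct image of $E\otimes A$ on $B$ has as direct summands $F\otimes A$, $F\otimes\mathcal W$, and $N$ copies of $F\otimes A\otimes M^{-1}$, where $M$ defines the tower. By Riemann–Roch, these have at least $\lambda(\nu)\operatorname{rk}F$ sections in total. ∎

### 3.4. Undecidability

**3.4.1. Proof of the Main Theorem.** Apply Theorem 3.3.1 to the data of 3.2. We now return to ordinary degrees on $C$. The bundle $E\otimes A$ has slope $\mu=k2^N(\nu+a)$, and we regard $\lambda$ as a function of $\mu$. Let $\mu_x$ correspond to
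$$\nu=w+\kappa+\frac1m\Big(\frac1p+\Big(1-\frac1p\Big)x\Big)\in J,$$
and put $\lambda_x=\lambda(\mu_x)$. Since $\nu_n$ corresponds to $x=p^{-n}$, Theorems 3.2.2 and 3.3.1 give (a) and (b) for semi-stable bundles on $C$.

To reach every large genus, let $\mu_-<\mu_0$ be the integer slope corresponding to $\nu=w+\kappa$. Every bundle $E$ with $\mu_{\max}(E)\le\mu_-$ embeds in a semi-stable bundle of the same rank and of slope $\mu_-$. To see this, suppose $\mu(E)<\mu_-$. Let $E_0\ne E$ be the largest subbundle of slope $\mu_-$, or zero if there is none. Choose $E\subset E^+$ of colength one in which $E_0$ remains saturated. By integrality, a subsheaf of $E^+$ of slope greater than $\mu_-$ would meet $E$ in a subsheaf of slope $\mu_-$. It would then lie in $E_0$, which is impossible. So $\mu_{\max}(E^+)\le\mu_-$, and we may repeat the step.

Consequently a semi-stable bundle of slope $t\in[0,\mu_1]$ has $h^0/\operatorname{rk}\le\lambda(\max(t,\mu_-))$, and one of negative slope has no sections. So for every sufficiently large $b$, the hypothesis of Lemma 2 of 3.1.2 holds with $\mathcal W=\mathcal O$ at every slope in $[\mu_0,\mu_1]$. A double cover of $C$ of step $b$ has genus $2g(C)-1+b$. By that lemma it satisfies (a) and (b), with $\mu_0$ and $\mu_1$ doubled.

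Finally, if $E$ attains equality, then by (a) so does each of its stable Jordan–Hölder factors. ∎

**3.4.2. Proof of the Corollary.** Take $\Sigma$ recursively enumerable but not recursive. For $x=67^{-n}$, the point $(\mu_x,\lambda_x)$ is computable from $n$. It lies in $\mathrm{BN}(C)$ exactly when $n\in\Sigma$. This proves (a).

For a single triple $(r,d,k)$, existence of a bundle is a constructible condition on a Quot scheme, and elimination theory decides it. A computable bound on the least rank would therefore decide $\Sigma$. This proves (b).

The integer triples with $r>0$, $d/r=\mu_x$ and $k/r=\lambda_x$ are the positive multiples of one computable triple. A description as in (c) would reduce membership in $\Sigma$ to a Boolean combination of polynomial inequalities and congruences in one integer variable. Such a problem is decidable, so (c) follows.

By the last assertion of the Main Theorem, all three arguments apply to stable bundles. ∎
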